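\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Pseudo-rotations and rational connectedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed symplectic manifold carrying a Hamiltonian pseudo-rotation is known to be uniruled. We show that if the spectral norms of the iterates grow sublinearly, then its quotient by holomorphic spheres is cohomologically trivial. In particular, a compact K\"ahler manifold with such a pseudo-rotation (over all fields) is rationally connected, hence projective and simply connected. The growth condition holds for the Anosov--Katok examples. We also prove it for non-degenerate pseudo-rotations of weakly monotone manifolds having one elliptic fixed point without positive resonances. The main tool is an inequality for the determinant of a subspace preserved by the quantum Steenrod power.
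\end{abstract}

\maketitle

\section{Introduction}

We study how many holomorphic spheres a closed symplectic manifold must contain if it carries a Hamiltonian pseudo-rotation, a map whose iterates have no more fixed points than Floer homology requires. The known answer is that a sphere passes through every point. We prove, under a growth condition on the iterates, that the spheres cannot all lie in the fibers of a cohomologically non-trivial map. For K\"ahler manifolds this is the step from uniruled to rationally connected.

The basic pseudo-rotations are the irrational elements of Hamiltonian circle actions with isolated fixed points. Others are obtained from these by the conjugation method \cite{AK,LRS}. For their dynamics on projective spaces see \cite{GG-pr}.

Shelukhin \cite{S1} proved that a pseudo-rotation of a monotone manifold with a certain Poincar\'e duality property forces the quantum Steenrod square of the point class to be deformed. At the same time \c{C}ineli, Ginzburg and G\"urel \cite{CGG1} obtained a deformed quantum product on weakly monotone manifolds, from conditions on the linearization at one fixed point. The duality assumption was removed in \cite{S2,CGG2}. Maps of finite order were treated in \cite{AS}, and the relation to rational Gromov--Witten invariants in \cite{Rez}. The strongest result in this line is due to Bai, Shelukhin, Wilkins and Xu \cite[Theorem 1.2]{BSWX}: on every closed symplectic manifold with an $\F_p$ pseudo-rotation, the $p$-th quantum Steenrod power of the point class is deformed.

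These conclusions already hold for $S^2\times T^2$ and $S^2\times K3$, so they cannot detect the base of a ruling. To detect it we replace the point class by the ideal generated by the class of a fiber, and the spectral invariant of a class by that of a determinant. The price is the growth condition, which we have not been able to remove in general; see Remark \ref{rmk:short}.

\section{Setup and main results}

Throughout, $(M,\om)$ is a closed connected symplectic manifold of dimension $2n>0$. We call a prime $p$ \emph{admissible} if $p=2$ or if $H^*(M;\Z)$ has no $p$-torsion. This excludes only finitely many primes. Fix an admissible $p$.

Write $\Fix(\phi)$ for the set of contractible fixed points of a Hamiltonian diffeomorphism $\phi$. As in \cite{BSWX}, $\phi$ is an \emph{$\F_p$ pseudo-rotation} if for every $k=p^j$, $j\geq1$, the set $\Fix(\phi^k)$ is finite and
\[\sum_{x\in\Fix(\phi^k)}\dim HF^{\mathrm{loc}}(\phi^k,x;\F_p)=\dim H^*(M;\F_p).\]
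This includes the pseudo-rotations of \cite{S1}, and degenerate fixed points are allowed. We call $\phi$ a \emph{non-degenerate} $\F_p$ pseudo-rotation if, for every $k\geq1$, $\Fix(\phi^k)$ consists of exactly $\dim H^*(M;\F_p)$ points, all non-degenerate.

Let $\Lambda$ be the field of series $\sum a_iT^{\lambda_i}$ with $a_i\in\F_p$ and real $\lambda_i\to+\infty$. Let $\cR$ be the ring of such series with $a_i\in\F_p[[u]]$. Here $u$ is the polynomial generator of $H^*(B\Z/p;\F_p)$, of degree $1$ if $p=2$ and of degree $2$ otherwise. The space $V=H^*(M;\Lambda)$ carries the quantum product $*$ and the quantum Steenrod power
\[\cQ:V\to V\otimes_\Lambda\cR,\]
which is additive and satisfies $\cQ(\lambda a)=\lambda^p\cQ(a)$ for $\lambda\in\Lambda$. Both are recalled in Section \ref{sec:prelim}.

For a Hamiltonian $H$ generating $\phi$ and $k\in\Z$, put $H^{(k)}(t,x)=kH(kt,x)$. It generates $\phi^k$. With $c(a,H)$ denoting the spectral invariant of $a\in V$, set
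\[\gamma(\phi)=\inf\big\{c(y,H)+c(y^{-1},H^{(-1)})\;:\;y\in V\text{ even and invertible}\big\}.\]
This number depends only on $\phi$ and $p$, and it is subadditive in $\phi$. It is at most the usual spectral norm, hence at most the Hofer norm. We say that $\phi$ has \emph{sublinear growth} if $\gamma(\phi^k)/k\to0$.

We call a non-zero homogeneous class $f\in H^{>0}(M;\F_p)$ \emph{stable} if the classical principal ideal $I=f\cup V$ satisfies
\[f*V\subset I,\qquad \cQ(I)\subset I\otimes\cR.\]
If there is no stable class, we call $M$ \emph{$\Z/p$-Steenrod irreducible}. The point class $\mu\in H^{2n}(M;\F_p)$ is stable when its quantum products and its quantum Steenrod power are undeformed.

The geometric counterpart of this notion is as follows. Let $M^{[k]}=\widetilde M^k/\pi_1(M)$, where $\widetilde M$ is the universal cover, with projections $\pr_i:M^{[k]}\to M$. For a compatible almost complex structure $J$ and $E>0$, let $R^k_E\subset M^{[k]}$ be the set of $k$-tuples lying on one connected, possibly nodal or constant, genus zero $J$-curve in $\widetilde M$ of area at most $E$. It is compact by Gromov's theorem. A class $f\in H^*(M;\F_p)$ is \emph{$J$-basic} if, for every $E$, we have $\pr_1^*f=\pr_2^*f$ on some neighborhood of $R^2_E$.

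\begin{rmk}\label{rmk:basic}
There are two sources of basic classes.
\begin{enumerate}[label=(\roman*)]
\item Suppose that for each $E$ the class $f$ is pulled back by a continuous map $\pi$, from $M$ to a manifold, which is constant on all $J$-spheres of area at most $E$. Then $f$ is basic, because $\pi\circ\pr_1$ and $\pi\circ\pr_2$ agree on $R_E^2$ and so are homotopic near it.
\item A class pulled back from $K(\pi_1(M),1)$ is basic, because the two maps from $M^{[2]}$ to this space are homotopic.
\end{enumerate}
If some point lies on no non-constant $J$-sphere, then collapsing the complement of a small ball around it shows that $\mu$ is basic. Thus the absence of basic classes of positive degree implies uniruledness. It is strictly stronger, as $S^2\times K3$ shows.
\end{rmk}

Our main result is the following.

\begin{thm}\label{thm:main}
Let $(M,\om)$ be a closed symplectic manifold admitting an $\F_p$ pseudo-rotation of sublinear growth. Then $M$ is $\Z/p$-Steenrod irreducible. Moreover, for every compatible $J$, every $J$-basic class of positive degree is zero.
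\end{thm}

The quantity $\lim\gamma(\phi^k)/k$ is continuous in Hofer's metric and vanishes on maps of finite order. Hence all Hofer limits of maps of finite order have sublinear growth, for every $p$. These include irrational rotations and the examples of \cite{AK,LRS}.

Sublinear growth also follows from a condition at a single point. Call $x\in\Fix(\phi)$ \emph{definite} if $D\phi_x$ is symplectically conjugate to a matrix in $U(n)$ whose eigenvalues $\zeta_1,\dots,\zeta_n$ satisfy
\[\zeta_1^{m_1}\cdots\zeta_n^{m_n}\neq1\quad\text{for all integers }m_j\geq0,\text{ not all zero}.\]
Resonances with exponents of mixed signs are allowed. For example, an isolated maximum of a Hamiltonian circle action is definite for every irrational element of the circle.

\begin{thm}\label{thm:definite}
Let $(M,\om)$ be weakly monotone, and let $\phi$ be a non-degenerate $\F_p$ pseudo-rotation with a definite fixed point. Then the sequence $\gamma(\phi^k)$ is bounded. In particular, the conclusions of Theorem \ref{thm:main} hold.
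\end{thm}

\begin{cor}\label{cor:main}
Let $(M,\om)$ be a closed symplectic manifold.
\begin{enumerate}[label=(\alph*)]
\item If $M$ admits an $\F_p$ pseudo-rotation of sublinear growth, then the map $H^{>0}(\pi_1(M);\F_p)\to H^{>0}(M;\F_p)$ is zero. In particular $b_1(M)=0$.
\item If $M$ is K\"ahler and admits such a pseudo-rotation for infinitely many $p$, then $M$ is projective, rationally connected and simply connected.
\item The conclusion of (b) holds if $M$ is K\"ahler and admits a Hamiltonian diffeomorphism of finite order with isolated fixed points.
\end{enumerate}
\end{cor}

In (b) and (c) the map is not required to be holomorphic. Part (c) should be compared with \cite{AS} and \cite[Theorem 1.3]{BSWX}, which give uniruledness for all non-trivial maps of finite order.

\begin{rmk}\label{rmk:short}
One would like Theorem \ref{thm:main} to hold for all pseudo-rotations. We do not prove this, so our theorem does not contain \cite[Theorem 1.2]{BSWX}. What we show without the growth condition is that, in the presence of a stable class, every $\F_p$ pseudo-rotation satisfies $\gamma(\phi^k)\geq\delta k$ for some $\delta>0$. We also do not claim that a Gromov--Witten invariant with two point constraints is non-zero.
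\end{rmk}

As in \cite{S1}, the proof sets a Lusternik--Schnirelmann inequality against an inequality coming from the Steenrod power. Let $I=I_0\otimes\Lambda$ for a subspace $I_0\subset H^*(M;\F_p)$ of dimension $s$. Define
\[c(I,H)=\inf\sum_{i=1}^s c(a_i,H),\qquad \Gamma_I(H)=-c(I,H)-c(I,H^{(-1)}).\]
The infimum is over the bases $a_1,\dots,a_s$ of $I$ that have determinant $1$ with respect to a fixed basis of $I_0$.

\begin{thm}\label{thm:LS}
Let $f\in H^{>0}(M;\F_p)$ be non-zero and homogeneous, and suppose that $I=f\cup V$ contains $f*V$. If $H$ generates $\phi$, then $\Gamma_I(H)\leq\gamma(\phi)\dim I$. If moreover $\Fix(\phi)$ is finite, then $\Gamma_I(H)>0$.
\end{thm}

The second inequality holds for all Hamiltonians, with an error controlled by the boundary depth $\beta$. For $p=2$, $I=\Lambda\mu$ and $\beta=0$ it reduces to the key inequality of \cite{S1}.

\begin{thm}\label{thm:St}
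Suppose that $I=I_0\otimes\Lambda$ satisfies $\cQ(I)\subset I\otimes\cR$. Then there is a constant $C_I$ such that for every Hamiltonian $H$,
\[c(I,H^{(p)})\leq p\cdot c(I,H)+C_I\,\beta(H^{(p)}).\]
\end{thm}

The link with geometry is the following.

\begin{prop}\label{prop:basic}
If there is a non-zero $J$-basic class of positive degree, then there is a stable class.
\end{prop}

These three statements imply Theorem \ref{thm:main}. Suppose that $f$ is stable, put $I=f\cup V$, and let $H$ generate an $\F_p$ pseudo-rotation $\phi$. Then $\beta(H^{(\pm p^j)})=0$ for all $j\geq1$, by \ref{F:beta} below. Theorems \ref{thm:LS} and \ref{thm:St} give
\[\gamma(\phi^{p^j})\dim I\;\geq\;\Gamma_I(H^{(p^j)})\;\geq\;p^j\,\Gamma_I(H),\qquad\Gamma_I(H)>0.\]
By subadditivity, $\gamma(\phi^k)\geq k\,\Gamma_I(H)/\dim I$ for all $k\geq1$. So $\phi$ does not have sublinear growth. The assertion on basic classes now follows from Proposition \ref{prop:basic}.

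\section{Preliminaries}\label{sec:prelim}

\subsection{Norms and determinants}\label{sec:norms}

On $\Lambda$ and $\cR$ we use the absolute value $|\sum a_iT^{\lambda_i}|=\exp(-\min\{\lambda_i:a_i\neq0\})$. All norms are non-Archimedean, and exterior powers are taken without regard to the grading.

A norm on a finite-dimensional $\Lambda$-space $V$ induces a norm on $\ext^sV$, the largest one with $\|v_1\wedge\dots\wedge v_s\|\leq\prod\|v_i\|$. We use three standard facts.
\begin{itemize}
\item The norm of a decomposable vector is the infimum of $\prod\|v_i\|$ over its decompositions.
\item Dual norms induce dual norms on exterior powers.
\item If $r=\dim V$, the wedge product $\ext^sV\times\ext^{r-s}V\to\ext^rV$ is a duality of normed spaces.
\end{itemize}
For norms with an orthogonal basis these are checked in a suitable such basis, and every norm is a uniform limit of norms of this kind; see \cite{BE}. In particular, if $\ba$ is the wedge of a basis of $I_0$, then $c(I,H)=\log\|\ba\|_H$, where $\|a\|_H=\exp c(a,H)$.

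By Weierstrass division, $\cR$ is a Euclidean domain, the Euclidean function being the order in $u$ of the coefficient of the lowest power of $T$. For a unit $g\in\cR$ this order is zero, and so
\begin{equation}\label{eq:unit}
|g|=|g(0)|,
\end{equation}
where $g(0)\in\Lambda$ is obtained by setting $u=0$.

For $0<\rho<1$ let $\cT_\rho\supset\cR$ be the ring of series $g=\sum g_ju^j$ with $g_j\in\Lambda$ and $|g_j|\rho^j\to0$. Give it the norm $|g|_\rho=\max|g_j|\rho^j$. If $g\in\cR$, then $|g|_\rho\to|g|$ as $\rho\to1$. For a normed $\Lambda$-space $X$ we put $\|\sum v_ju^j\|_\rho=\max\|v_j\|\rho^j$ on $X\otimes\cT_\rho$. Gauss's lemma gives $\|gv\|_\rho=|g|_\rho\|v\|_\rho$.

\subsection{Floer homology and spectral invariants}

For monotone manifolds the material of this subsection is classical; see \cite{Oh}. For general $M$ we use the Floer theory of Bai and Xu \cite[Theorems A--F, H--K and Section 1.3]{BX}, as is done in \cite{BSWX}. Besides their stated theorems, we use three features of their construction: an empty moduli space contributes zero, a regular moduli space without automorphisms contributes its ordinary count, and the counts modulo $p$ are reductions of integer counts.

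For non-degenerate $H$, the Floer complex $(CF(H),d)$ is a finite-dimensional complex over $\Lambda$, normed by the exponential of the action. The contractible orbits form an orthogonal basis, and $\|d\|\leq1$. We identify its homology with $V$ by the PSS isomorphism. The pair-of-pants product then makes $V$ into a unital supercommutative algebra. On $H^*(M;\F_p)$ the product $*$ agrees with $\cup$ modulo positive powers of $T$.

The number $\|a\|_H=\exp c(a,H)$ is the least norm of a cycle representing $a$. The boundary depth $\beta(H)$ is the least $b\geq0$ such that every boundary $z$ has a primitive of norm at most $\exp(b)\|z\|$. Both $c$ and $\beta$ are continuous in the $C^0$ norm of $H$ (see \cite{U2} for $\beta$), and they extend to all Hamiltonians. We need the following properties.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F:norm} $\|\cdot\|_H$ is a norm on $V$, monotone in $H$. It depends only on the mean of $H$ and on the homotopy class of its flow. Every basis of $H^*(M;\F_p)$ is orthonormal for $\|\cdot\|_0$.
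\item\label{F:tri} $\|a*b\|_{H\#K}\leq\|a\|_H\|b\|_K$, where $H\#K$ generates the composition of the flows.
\item\label{F:spec} For non-degenerate $H$ and $a\neq0$, the number $c(a,H)$ lies in a countable set determined by $a$ and the action spectrum of $H$.
\item\label{F:Morse} If $G$ is a Morse function and $Z$ is a cycle Poincar\'e dual to $f\in H^*(M;\F_p)$, then $c(f,\eps G)\leq\eps\max_ZG$ for all small $\eps>0$.
\item\label{F:PD} There is a non-degenerate pairing on $V$ with $\langle a*b,b'\rangle=\langle a,b*b'\rangle$, for which $\|\cdot\|_H$ and $\|\cdot\|_{H^{(-1)}}$ are dual norms; cf.\ \cite{EP,U1}.
\item\label{F:Seidel} If $H$ and $K$ generate the same diffeomorphism, then $\|a\|_K=\|y*a\|_H$ for some even invertible $y$ and all $a$; cf.\ \cite{Sei97}. This is why $\gamma(\phi)$ does not depend on $H$.
\item\label{F:beta} Suppose that $H$ generates a map with finitely many contractible fixed points, whose local Floer homologies have total dimension $\dim V$. Then $\beta(H)=\beta(H^{(-1)})=0$. Indeed, all finite bars of a small perturbation come from the local complexes, and so are short; see \cite{S1} and \cite[Section 3]{BSWX}.
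\end{enumerate}

\subsection{The equivariant theory}\label{sec:eq}

For odd $p$ let $\theta$ be the generator of $H^1(B\Z/p;\F_p)$, and write $X\langle\theta\rangle=X\oplus\theta X$. For $p=2$ put $X\langle\theta\rangle=X$.

In \cite{BX} the PSS map and the map SSP in the opposite direction are not known to be mutually inverse. Let $\Theta:V\to V$ be their composition. It is the identity modulo positive powers of $T$. Let $QSt$ be the operation of \cite[Theorem H]{BX}. By the usual neck-stretching homotopies, as in \cite[Theorem J(4)]{BX}, the three operations
\begin{equation}\label{eq:three}
\Theta(a),\qquad\Theta(a*b),\qquad QSt(a)
\end{equation}
count stable $J$-holomorphic spheres with $2$, $3$ and $p+1$ marked points, the last one $\Z/p$-equivariantly. We set $\cQ=\Theta^{-1}\circ QSt$. On $H^*(M;\F_p)$ it agrees with the classical total power $St$ modulo positive powers of $T$.

For odd admissible $p$, the class $QSt(a)$ has no $\theta$-component. Indeed, a homogeneous $a\in H^*(M;\F_p)$ lifts to an integral class, so the equivariant class $a^{\otimes p}$ does too. Hence each $T$-coefficient $A+\theta B$ of $QSt(a)$ is the reduction of an integral class on $M\times B\Z/p$. Its Bockstein is $uB$, so $B=0$. This is the only use of admissibility.

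The next property is the equivariant pair-of-pants product of Seidel \cite{Sei15} and Shelukhin--Zhao \cite{SZ}, together with its comparison with the quantum Steenrod power, due to Wilkins \cite{W1,W2}. For general $M$ see \cite[Theorems I, J and Section 1.3]{BX}.

\begin{enumerate}[label=(F\arabic*),start=8]
\item\label{F:eq} Let $H$ and $H^{(p)}$ be non-degenerate. The module $C_{eq}=CF(H^{(p)})\otimes\cR\langle\theta\rangle$ has an $\cR$-linear differential $d+\delta$, where $\delta$ does not increase the action and strictly raises the degree in $H^*(B\Z/p;\F_p)$. There is an $\cR$-linear isomorphism
\[\Psi:V\otimes\cR\langle\theta\rangle\to H(C_{eq}),\]
which reduces to the PSS map at $u=\theta=0$. For every $a\in V$ and $\eps>0$, the class $\Psi(\cQ a)$ has a representative of action at most $p\,c(a,H)+\eps$.
\end{enumerate}
In the notation of \cite{BX}, $\Psi$ is $\Theta$ followed by the inverse of the equivariant SSP map.

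When $M$ is weakly monotone, the counts \eqref{eq:three} are the classical ones. For $QSt$ this is \cite[Theorem H(2)]{BX}, and for the other two it is the same comparison without the group action. Then $\Theta=\id$, and the operations of Seidel and Wilkins \cite[Section 4]{SW}, taken modulo $\theta$, give the following. We use it only for Theorem \ref{thm:definite}.

\begin{enumerate}[label=(F\arabic*),start=9]
\item\label{F:Cartan} For even $a\in V$ there is an $\cR$-linear endomorphism $\Sigma_a$ of $V\otimes\cR$. The map $a\mapsto\Sigma_a$ is a unital ring homomorphism, $\Sigma_a(\cQ b)=\cQ(a*b)$, and at $u=0$ the operator $\Sigma_a$ is multiplication by $a^{*p}$.
\end{enumerate}

\section{Proof of Theorem \ref{thm:main}}

It remains to prove Theorems \ref{thm:LS} and \ref{thm:St} and Proposition \ref{prop:basic}. We then deduce Corollary \ref{cor:main}.

\subsection{The Lusternik--Schnirelmann inequality}

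The following lemma is a uniform version of a well-known inequality; cf.\ \cite{GG-ai}. The deformation used to prove it comes from \cite{How,BHS}.

\begin{lma}\label{lma:LS}
Let $H$ generate $\phi$ with $\Fix(\phi)$ finite, and let $0\neq f\in H^{>0}(M;\F_p)$. There is $\eta>0$ such that $c(f*a,H)\leq c(a,H)-\eta$ for all $a\in V$.
\end{lma}

\begin{proof}
Choose a closed ball $B\subset M$ containing $\Fix(\phi)$ in its interior, and a cycle $Z\subset M\setminus B$ dual to $f$. Let $G$ be a function which vanishes on $B$ and is negative on $Z$. Apply \ref{F:Morse} to a Morse function $G'\geq G$ which is negative on $Z$. This gives $c(f,\eps G)<0$ for all small $\eps>0$.

Let $H'$ be non-degenerate and $C^2$-close to $H$, with time-one map $\phi'$. By compactness there is $\eps>0$, independent of $H'$, such that for $0\leq s\leq\eps$ all contractible fixed points of $\phi_G^{-s}\phi'$ are close to $\Fix(\phi)$. Near these points $G$ vanishes and $\phi_G^{-s}\phi'=\phi'$. Thus $(-sG)\#H'$ is non-degenerate and has the same action spectrum as $H'$. By \ref{F:spec} and continuity, $c(a,(-sG)\#H')$ is independent of $s$.

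Letting $H'\to H$ we obtain $c(a,(-\eps G)\#H)=c(a,H)$. Now \ref{F:tri} gives $c(f*a,H)\leq c(f,\eps G)+c(a,H)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LS}]
Let $s=\dim I$, let $\ba$ be the wedge of a basis of $f\cup H^*(M;\F_p)$, and let $F$ be the operator $a\mapsto f*a$. Modulo positive powers of $T$, it is the cup product with $f$, which has rank $s$. Since $F(V)\subset I$, it follows that $F(V)=I$ and that the operator norm $\|\ext^sF\|_0$ equals $1$.

By \ref{F:PD} and supercommutativity, $\ker F=I^\perp$. So $\ext^sF$ has rank one and is of the form $v\mapsto\lambda\langle\ba,v\rangle\ba$ with $\lambda\in\Lambda$. By \ref{F:PD} again,
\[\|\ext^sF\|_H=|\lambda|\,\|\ba\|_H\,\|\ba\|_{H^{(-1)}}.\]
Taking $H=0$ shows that $|\lambda|=1$. Therefore
\begin{equation}\label{eq:Gamma}
\Gamma_I(H)=-\log\|\ext^sF\|_H.
\end{equation}

If $\Fix(\phi)$ is finite, Lemma \ref{lma:LS} gives $\|F\|_H\leq\exp(-\eta)$. Hence $\Gamma_I(H)\geq s\eta>0$.

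Now let $y$ be even and invertible. Multiplication by $y$ maps $(V,\|\cdot\|_0)$ to $(V,\|\cdot\|_H)$ with norm at most $\|y\|_H$. Its inverse has norm at most $\|y^{-1}\|_{H^{(-1)}}$. As $F=y^{-1}Fy$,
\[1=\|\ext^sF\|_0\leq\big(\|y\|_H\,\|y^{-1}\|_{H^{(-1)}}\big)^s\,\|\ext^sF\|_H.\]
Taking the infimum over $y$ and using \eqref{eq:Gamma}, we get $\Gamma_I(H)\leq s\gamma(\phi)$.
\end{proof}

\subsection{The Steenrod inequality}

Homological perturbation is applied to equivariant Floer complexes in \cite{S1,S3}. Here we give $u$ a weight $\rho<1$, which makes the perturbation series converge with no assumption on the periodic points.

\begin{lma}\label{lma:U}
Let $H$ and $H^{(p)}$ be non-degenerate, and let $0<\rho<\exp(-2\beta(H^{(p)}))$. There is an $\cR$-linear map $U:V\otimes\cR\to V\otimes\cT_\rho$, equal to the identity at $u=0$, such that
\[\|U(\cQ a)\|_{H^{(p)},\rho}\leq\|a\|_H^p\qquad\text{for all }a\in V.\]
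\end{lma}

\begin{proof}
Put $C=CF(H^{(p)})$ and $\beta=\beta(H^{(p)})$. By \cite{UZ} there is an orthogonal splitting $C=V\oplus B\oplus B'$ with the following properties: $V\oplus B=\ker d$, the norm on $V$ is $\|\cdot\|_{H^{(p)}}$, and $d:B'\to B$ is an isomorphism whose inverse has norm at most $\exp(\beta)$. Let $\pi$ be the projection to $V$. Let $K$ be $d^{-1}$ on $B$ and zero on the other two summands. Then $dK+Kd=\id-\pi$.

Extend these maps to $C\otimes\cT_\rho\langle\theta\rangle$ with the usual signs, and give $\theta$ the weight $\rho^{1/2}$. By \ref{F:eq}, $\|\delta\|\leq\rho^{1/2}$, so $\|\delta K\|<1$. By the perturbation lemma,
\[\pi'=\pi\sum_{j\geq0}(-\delta K)^j\]
is a chain homotopy equivalence from $C_{eq}\otimes_\cR\cT_\rho$ to $V\otimes\cT_\rho\langle\theta\rangle$, the latter equipped with some differential $d'$. Moreover $\|\pi'\|\leq1$, and $\pi'$ reduces to $\pi$ at $u=\theta=0$.

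Since $\Psi$ is an isomorphism, over the fraction field of $\cT_\rho$ the homology of $d'$ has the same dimension as the underlying space. Hence $d'=0$, and $\pi'$ is defined on homology classes.

Let $U$ be the restriction of $\pi'\circ\Psi$ to $V\otimes\cR$, followed by discarding the $\theta$-component. It is the identity at $u=0$. The estimate follows from the last assertion of \ref{F:eq} and from $\|\pi'\|\leq1$.
\end{proof}

We next test $\cQ$ on determinants of invariant subspaces, an idea modeled on weak admissibility in $p$-adic Hodge theory. With Section \ref{sec:definite} in mind, we allow the subspace to depend on $u$.

Let $W$ be a direct summand of $V\otimes\cR$ of rank $s$. Let $I\subset V$ be its image at $u=0$, and assume that $\cQ(I)\subset W$. Fix a generator $\ba$ of $\ext^sI$. Since $\cR$ is Euclidean, $W$ is free, and $\ext^sW$ has a generator $w$ with $w(0)=\ba$. Define $g\in\cR$ by
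\begin{equation}\label{eq:g}
\cQ a_1\wedge\dots\wedge\cQ a_s=g\,w,\qquad\text{where }a_1\wedge\dots\wedge a_s=\ba.
\end{equation}
A change of basis of $I$ multiplies the left side by the $p$-th power of its determinant. So $g$ does not depend on the decomposition of $\ba$.

\begin{prop}\label{prop:det}
For every Hamiltonian $H$ and every $0<\rho<\exp(-2\beta(H^{(p)}))$,
\[|g|_\rho\,\|\ba\|_{H^{(p)}}\leq\|\ba\|_H^p.\]
In particular, if $\beta(H^{(p)})=0$ then $|g|\,\|\ba\|_{H^{(p)}}\leq\|\ba\|_H^p$.
\end{prop}

\begin{proof}
Since $g$ is independent of $H$, we may assume by continuity that $H$ and $H^{(p)}$ are non-degenerate. Take $U$ from Lemma \ref{lma:U}. The constant term of $(\ext^sU)w$ is $\ba$. Therefore
\[|g|_\rho\,\|\ba\|_{H^{(p)}}\leq\|g\,(\ext^sU)w\|_{H^{(p)},\rho}=\|U\cQ a_1\wedge\dots\wedge U\cQ a_s\|_{H^{(p)},\rho}\leq\prod_i\|a_i\|_H^p.\]
Take the infimum over the decompositions of $\ba$. For the last assertion let $\rho\to1$.
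\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:St}]
Take $W=I\otimes\cR$, and let $w=\ba$ be the wedge of a basis of $I_0$. Then $g$ involves only non-negative powers of $T$, and its $T^0$-coefficient is the determinant of $St$ on $I_0[u]$. The $u$-linear extension of $St$ to $H^*(M;\F_p)[u]$ is injective, since it is triangular for the degree filtration with non-zero monomials on the diagonal. So this determinant is non-zero, and for some $m\geq0$ we have
\begin{equation}\label{eq:gone}
|g|=1,\qquad |g|_\rho\geq\rho^m.
\end{equation}
Letting $\rho$ increase to $\exp(-2\beta(H^{(p)}))$ in Proposition \ref{prop:det} proves the theorem with $C_I=2m$.
\end{proof}

\subsection{Basic classes}

Let $N$ be a space with an action of $\Z/p$, with generator $\sigma$. For homogeneous $b\in H^*(N;\F_p)$, let $\Nm(b)\in H^*_{\Z/p}(N;\F_p)$ be the pull-back of the external power $b^{\otimes p}$ under $z\mapsto(z,\sigma z,\dots,\sigma^{p-1}z)$. This operation is natural and is multiplicative up to sign. It equals $St$ when the action is trivial. We let $\Z/p$ act on $M^{[p+1]}$ by permuting the first $p$ coordinates cyclically.

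\begin{lma}\label{lma:support}
Fix $J$ and $E$. Let $N_2$, $N_3$ and $N$ be open neighborhoods of $R_E^2$, $R_E^3$ and $R_E^{p+1}$, with $N$ invariant. There are compactly supported classes $\kappa_2$ on $N_2$, $\kappa_3$ on $N_3$, and $\kappa$ on $N$, the last one equivariant, all with Novikov coefficients, such that for homogeneous $a,b\in H^*(M;\F_p)$, modulo $T^E$,
\begin{align*}
\Theta(a)&=(\pr_2)_*(\kappa_2\cup\pr_1^*a),\\
\Theta(a*b)&=(\pr_3)_*(\kappa_3\cup\pr_1^*a\cup\pr_2^*b),\\
QSt(a)&=\big[(\pr_{p+1})_*\big(\kappa\cup\Nm(\pr_1^*a)\big)\big].
\end{align*}
The bracket denotes the coefficient of $\theta$ if $p$ is odd, and is to be ignored if $p=2$.
\end{lma}

\begin{proof}
The operations \eqref{eq:three} are induced by chain maps of Morse complexes, and may be computed with the given $J$ and any Morse--Smale pair. Their matrix coefficients count stable spheres whose marked points lie on prescribed stable or unstable manifolds. Choose a pair for which these manifolds are the cells of a fine triangulation and of its dual decomposition.

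Dualizing the inputs turns each chain map into a cellular cycle in $M^k$, for the product cell structure. For $QSt$ we get an equivariant cycle. When $p$ is odd, this uses the self-duality over $\F_p[[u]]$ of the $2$-periodic resolution, whose pairing is the coefficient of $\theta$.

The domain of a stable sphere is simply connected. So the moduli spaces, together with their boundary strata, split according to the lifts of the product cells to $M^{[k]}$, and the cycles lift to $M^{[k]}$. A lifted cell occurs modulo $T^E$ only if its moduli space is non-empty, and then its closure meets the compact set $R^k_E$. For a fine enough triangulation, the cycles therefore have compact support in the given neighborhoods. Their Poincar\'e duals are the required classes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:basic}]
By naturality, the $J$-basic classes form a graded subspace closed under the classical Steenrod operations. Let $f$ be a non-zero homogeneous basic class of maximal degree. All Steenrod operations of positive degree kill $f$. So $St(f)=\lambda u^mf$ for some $\lambda\in\F_p^\times$ and $m\geq0$.

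Fix $E$. Forgetting coordinates maps $R_E^k$ to $R^2_E$. Hence we may choose the neighborhoods in Lemma \ref{lma:support} so that on each of them the pull-backs of $f$ by the first and last projections agree. The map $\pr_{p+1}$ is invariant, so on $N$ we have
\[\Nm(\pr_1^*f)=\Nm(\pr_{p+1}^*f)=\pr_{p+1}^*St(f)=\lambda u^m\pr_{p+1}^*f.\]
The projection formula now gives, for homogeneous $a$ and $b$,
\begin{gather*}
\Theta(f\cup a)=f\cup\Theta(a),\qquad\Theta((f\cup a)*b)=f\cup\Theta(a*b),\\
QSt(f\cup a)=\pm\lambda u^mf\cup QSt(a).
\end{gather*}
These identities hold modulo $T^E$ for every $E$, hence exactly. By the first one, $\Theta^{-1}$ preserves $I=f\cup V$. The second, with $a=1\in H^0(M;\F_p)$, then gives $f*V\subset I$. The third gives $\cQ(I)\subset I\otimes\cR$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Part (a) follows from Theorem \ref{thm:main} and Remark \ref{rmk:basic}(ii).

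For (b), let $J$ be the complex structure. We use the rational quotient of Campana \cite{Ca92,Ca04}; see also \cite{KMM}. It provides a dense Zariski open set $M_0\subset M$ and a proper holomorphic submersion $\pi:M_0\to B$ with rationally chain connected general fiber, such that a very general fiber contains every rational curve of $M$ that meets it. If $B$ is a point, then $M$ is rationally chain connected. It is then projective \cite{Ca81}, rationally connected and simply connected \cite{Ca92,KMM}.

Suppose that $m=\dim_{\mathbb C}B>0$, and fix a very general fiber $X=\pi^{-1}(b)$. We claim that for every $E$ there is a ball $D\ni b$ such that each rational curve of area at most $E$ meeting $\pi^{-1}(D)$ lies in a fiber. Otherwise there is a sequence of such curves, none lying in a fiber, whose Gromov limit meets $X$. The limit is a connected union of rational curves, so it lies in $X$. The curves of the sequence then eventually lie over a coordinate ball of $B$. By the maximum principle they lie in fibers, a contradiction.

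Compose $\pi$ with the collapse of the complement of $D$, and extend by the base point. This gives a continuous map $M\to S^{2m}$ which is constant on all rational curves of area at most $E$. It pulls back the generator to the Poincar\'e dual $f$ of $X$. By Remark \ref{rmk:basic}(i), $f$ is basic modulo every prime. Since $\int_X\om^{n-m}>0$, it is non-zero modulo all but finitely many primes. This contradicts Theorem \ref{thm:main}.

For (c), let $p$ be an admissible prime not dividing the order of $\phi$. Each $\phi^{p^j}$ generates the same group as $\phi$, so it has isolated fixed points. At these points its differential is conjugate to a unitary matrix without eigenvalue $1$. All generators of the Floer complex therefore have the same parity, and the differential vanishes. So $\phi$ is an $\F_p$ pseudo-rotation. As $\gamma(\phi^k)$ takes finitely many values, (b) applies.
\end{proof}

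\section{Proof of Theorem \ref{thm:definite}}\label{sec:definite}

Let $H$ generate $\phi$, and let $x$ be the definite fixed point. We write $\|\cdot\|_k$ for $\|\cdot\|_{H^{(k)}}$ and omit the sign $*$. Thus $\|ab\|_{k+l}\leq\|a\|_k\|b\|_l$ for all $k,l\in\Z$.

The point $x$ yields classes whose products lose no action. From them we construct an idempotent on whose factor the spectral norm stays bounded. The Steenrod inequality then shows that this idempotent is the unit.

\subsection{Products at the definite point}

Normalize the Conley--Zehnder index to be $n$ at the maximum of a small Morse function, and fix a capping of the orbit of $x$. There are real numbers $\nu_1,\dots,\nu_n$ with $\zeta_j=\exp(\pm2\pi i\nu_j)$, the sign being the same for all $j$, such that the $k$-th iterate $x^{(k)}$ has index $\sum_j(2\lfloor k\nu_j\rfloor+1)$ for all $k\neq0$. Each $\nu_j$ is irrational. For $k\neq0$ let $\nu(k)\in(0,1)^n$ be the vector of fractional parts of the numbers $k\nu_j$. Put
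\[P_\eta=\{k\in\Z\setminus\{0\}:\nu(k)\in(0,\eta)^n\},\qquad 0<\eta\leq1.\]

\begin{lma}\label{lma:gaps}
Each set $P_\eta$ has bounded gaps in $\Z$.
\end{lma}

\begin{proof}
Let $G\subset\R^n/\Z^n$ be the closure of the group generated by $(\nu_1,\dots,\nu_n)$. Its Lie algebra is the orthogonal complement of $L=\{m\in\Z^n:\sum m_j\nu_j\in\Z\}$. Since $x$ is definite, the rational subspace $L\otimes\R$ contains no non-zero vector with non-negative coordinates. By Gordan's alternative, $L^\perp$ contains a vector with positive coordinates. So $G\cap(0,\eta)^n$ is a non-empty open subset of $G$. A minimal rotation visits such a set with bounded gaps.
\end{proof}

For $k\neq0$ the differential of $CF(H^{(k)})$ vanishes. Hence the orbits, multiplied by suitable powers of $T$, form an orthonormal basis of $(V,\|\cdot\|_k)$. Let $\xi_k(y)\in\Lambda$ be the coefficient of $x^{(k)}$ in $y$. Call $y\in V$ \emph{$k$-good} if $y$ is even and
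\[\|y\|_k=|\xi_k(y)|=1.\]
The basis vector $x^{(k)}$ is $k$-good. If $y$ is $k$-good, $y'$ is even and $\|y-y'\|_k<1$, then $y'$ is $k$-good.

The next lemma is the product formula for extremal partitions from \cite{CGG1}. We recall the argument because we need iterates of both signs.

\begin{lma}\label{lma:good}
Let $y_i$ be $k_i$-good for $i=1,\dots,r$, and suppose that $\sum\nu(k_i)\in(0,1)^n$. Then $k=\sum k_i$ is non-zero, $\nu(k)=\sum\nu(k_i)$, and $y_1\cdots y_r$ is $k$-good.
\end{lma}

\begin{proof}
The first two assertions are clear, and by induction we may take $r=2$. Choose a map $\chi$ from the pair of pants to $\R/\Z$ which equals $k_1t$, $k_2t$ and $kt$ on the three ends. The Hamiltonian one-form $H(\chi,\cdot)\,d\chi$ has zero curvature. When the product is computed with it in our orthonormal bases, each solution is weighted by $T$ raised to its energy. Solutions of zero energy are flat sections. The only flat section with output $x^{(k)}$ is the one through $x$, and its inputs are $x^{(k_1)}$ and $x^{(k_2)}$.

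The index of this section is $2\sum_j(\lfloor k_1\nu_j\rfloor+\lfloor k_2\nu_j\rfloor-\lfloor k\nu_j\rfloor)=0$. An element of the kernel of its linearized operator decays at the ends, so by the energy identity for the linearized flat connection it is parallel, and hence zero. The section is therefore regular and counts as $\pm1$. Thus $\xi_k(y_1y_2)$ differs from $\pm\xi_{k_1}(y_1)\xi_{k_2}(y_2)$ by an element of absolute value less than $1$. Finally, $\|y_1y_2\|_k\leq1$.
\end{proof}

\subsection{Bounded factors}

The even part $V_{ev}$ is a finite-dimensional commutative algebra over $\Lambda$, which is a perfect field of characteristic $p$. Let $e_1,\dots,e_t$ be its primitive idempotents. Each $e_iV_{ev}$ is the sum of a field $K_i$ and a nilpotent ideal. Put $S=K_1\times\dots\times K_t$. Fix a power $q$ of $p$ with $q\geq\dim V$. Then $a^q\in S$ for all $a\in V_{ev}$.

For $y\in S$ let $|y|_i$ be the absolute value of $e_iy$, for the unique extension of $|\cdot|$ to $K_i$. Following \cite{EP}, consider
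\[\ell_i(k)=\log\|e_i\|_k,\qquad\gamma_i(k)=\ell_i(k)+\ell_i(-k).\]
These are subadditive functions on $\Z$, hence Lipschitz. By equivalence of norms, there is $C\geq1$ with $\|z\|_0\leq C|z|_i$ for all $i$ and $z\in K_i$. Applying this to $z$ and to its inverse in $K_i$, we obtain
\begin{equation}\label{eq:scalar}
C^{-1}|y|_i\exp\ell_i(k)\leq\|e_iy\|_k\leq C|y|_i\exp\ell_i(k),\qquad y\in S,\ k\in\Z.
\end{equation}
Since $\|e_iy\|_k\leq C\|y\|_k$, it follows that
\begin{equation}\label{eq:upper}
|y|_i\leq C^2\exp(-\ell_i(k))\qquad\text{if }y\in S\text{ and }\|y\|_k\leq1.
\end{equation}

Call the index $i$ \emph{bounded} if $\gamma_i$ is a bounded function. We always have
\[0\leq\ell_i(k)+\ell_i(l)-\ell_i(k+l)\leq\gamma_i(l).\]
So for bounded $i$ the function $\ell_i$ is a quasimorphism. There are then real numbers $\tau_i$ and $C'>0$ with
\begin{equation}\label{eq:linear}
|\ell_i(k)-k\tau_i|\leq C'\qquad\text{for all bounded }i\text{ and all }k\in\Z.
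\end{equation}

It suffices to prove that all indices are bounded. Indeed, the invertible element $\sum_iT^{k\tau_i}e_i$ then shows that $\gamma(\phi^k)\leq2C'$.

\begin{lma}\label{lma:bounded}
For every $0<\eta\leq1$ there are $k\in P_\eta$ and a $k$-good $y\in S$ such that $e_iy=0$ for all unbounded $i$.
\end{lma}

\begin{proof}
Fix $l\in P_{\eta/(qt)}$. If there are no unbounded indices, take the $q$-th power of an $l$-good class.

Otherwise let $i$ be unbounded, and let $\eta'$ be the least coordinate of $\nu(l)$. For $m\in P_{\eta'}$ we have $\nu(m)+\nu(l-m)=\nu(l)$. Choose an $m$-good class $z$ and an $(l-m)$-good class $z'$. By Lemma \ref{lma:good}, $y_i=z^q(z')^q\in S$ is $ql$-good. Apply \eqref{eq:upper} to $z^q$ and $(z')^q$, and then \eqref{eq:scalar} to $y_i$. This gives
\[\|e_iy_i\|_{ql}\leq C^5\exp\big(\ell_i(ql)-\ell_i(qm)-\ell_i(ql-qm)\big)\leq C^5\exp\big(\gamma_i(ql)-\gamma_i(qm)\big).\]
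The function $\gamma_i$ is Lipschitz, non-negative and unbounded, and $qP_{\eta'}$ has bounded gaps by Lemma \ref{lma:gaps}. So we can choose $m$ to make the right side less than $1$. Then $(1-e_i)y_i$ is $ql$-good. By Lemma \ref{lma:good}, the product of these classes over all unbounded $i$ has the required properties.
\end{proof}

\begin{lma}\label{lma:e}
For every $\eps>0$ there are a set $A$ of bounded indices, an integer $k\neq0$ and a $k$-good class $y\in S$ such that
\[e_iy=0\quad\text{for }i\notin A,\qquad |y|_i\geq\exp(-k\tau_i-\eps)\quad\text{for }i\in A.\]
\end{lma}

\begin{proof}
Put $C''=C'+\log C$ and choose an integer $N>C''/\eps$. Take $k$ and $y$ from Lemma \ref{lma:bounded} with $\eta=N^{-t}$. Set $\lambda_i=-\log|y|_i-k\tau_i$ if $e_iy\neq0$, and $\lambda_i=+\infty$ otherwise. By \eqref{eq:scalar} and \eqref{eq:linear},
\[\|e_iy^j\|_{jk}\leq\exp(C''-j\lambda_i)\qquad\text{for all }j\geq1.\]

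For each $i$, at most one of the $t+1$ numbers $j=1,N,\dots,N^t$ satisfies $\eps<j\lambda_i\leq C''$. Choose one of them, $j$, for which this holds for no $i$. Let $A=\{i:j\lambda_i\leq\eps\}$. The class $y^j$ is $jk$-good by Lemma \ref{lma:good}, and $\|e_iy^j\|_{jk}<1$ for $i\notin A$. So $\sum_{i\in A}e_iy^j$ is $jk$-good, and it satisfies the lemma with $jk$ in place of $k$.
\end{proof}

\subsection{The idempotent is the unit}

Let $A$ be a non-empty set of bounded indices. Put
\[e=\sum_{i\in A}e_i,\qquad s=\dim eV,\qquad\tau=\sum_{i\in A}\tau_i\dim e_iV.\]
Let $D(k)$ be the norm of the $s$-th exterior power of multiplication by $e$, viewed as a map from $(V,\|\cdot\|_{-k})$ to $(V,\|\cdot\|_k)$. The next proof uses the splitting by the Steenrod operations of idempotents, which also appears in \cite{Sei25}.

\begin{lma}\label{lma:D}
$D(k)\geq\exp(2k\tau)$ for all $k\neq0$.
\end{lma}

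\begin{proof}
We first prove this up to a constant factor. The class $z=\sum_{i\in A}T^{-k\tau_i}e_i$ satisfies $\|z\|_{-k}\leq\exp C'$. Consider the composition
\[(V,\|\cdot\|_0)\xrightarrow{\ z\ }(V,\|\cdot\|_{-k})\xrightarrow{\ e\ }(V,\|\cdot\|_k)\xrightarrow{\ z\ }(V,\|\cdot\|_0).\]
Its $s$-th exterior power has the eigenvalue $T^{-2k\tau}$. Hence
\begin{equation}\label{eq:rough}
D(k)\geq\exp(2k\tau-2sC').
\end{equation}

Let $\Omega$ be the wedge of a basis of $H^*(M;\F_p)$. Choose generators $\ba$ and $\ba'$ of the top exterior powers of $eV$ and $(1-e)V$ with $\ba\wedge\ba'=\Omega$. The operator $\ext^se$ sends $v$ to $((v\wedge\ba')/\Omega)\,\ba$. Therefore
\begin{equation}\label{eq:D}
D(k)=\|\ba\|_k\,\|\ba'\|_{-k}\,/\,\|\Omega\|_{-k}.
\end{equation}

All iterates of $H$ have zero boundary depth. Proposition \ref{prop:det} and \eqref{eq:gone}, for $I=V$, give $\|\Omega\|_{pm}\leq\|\Omega\|_m^p$ for $m=\pm k$. By \ref{F:PD}, $\|\Omega\|_m\|\Omega\|_{-m}=|\langle\Omega,\Omega\rangle|=1$ for all $m$. Hence $\|\Omega\|_{-pk}=\|\Omega\|_{-k}^p$.

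By \ref{F:Cartan}, $V\otimes\cR$ is the direct sum of the images $W$ and $W'$ of $\Sigma_e$ and $\Sigma_{1-e}$. At $u=0$ these reduce to $eV$ and $(1-e)V$, and they contain $\cQ(eV)$ and $\cQ((1-e)V)$ respectively. Let $w,g$ and $w',g'$ be the corresponding data in \eqref{eq:g}.

The vector $w\wedge w'$ is $\Omega$ times a unit of $\cR$ which equals $1$ at $u=0$. By \eqref{eq:unit} this unit has absolute value $1$. Wedging the two equations \eqref{eq:g} and using \eqref{eq:gone} for $I=V$, we get $|g|\,|g'|=1$. So Proposition \ref{prop:det} gives
\[\|\ba\|_{pk}\,\|\ba'\|_{-pk}\leq\big(\|\ba\|_k\,\|\ba'\|_{-k}\big)^p.\]
By \eqref{eq:D}, $D(pk)\leq D(k)^p$. Thus $D(k)\geq D(p^jk)^{1/p^j}$ for all $j$. Apply \eqref{eq:rough} to $p^jk$ and let $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:definite}]
A non-zero idempotent $e$ of $V_{ev}$ has $\|e\|_0\geq1$. If equality holds, then $e$ reduces to a non-zero idempotent of $H^*(M;\F_p)$, which must be $1$. In that case $\|1-e\|_0<1$, so $e=1$. There are finitely many idempotents. Hence we can fix $\eps>0$ such that $1$ is the only non-zero idempotent with $\|e\|_0\leq\exp(3\eps\dim V)$.

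Take $A$, $k$ and $y$ from Lemma \ref{lma:e}. The set $A$ is non-empty because $y\neq0$. Define $e$, $s$ and $\tau$ as above. Multiplication by $y^2$ is a map
\[Y:(V,\|\cdot\|_{-k})\to(V,\|\cdot\|_k)\]
of norm at most $1$, with image $eV$. Its determinant on $eV$ has absolute value
\[\prod_{i\in A}|y|_i^{2\dim e_iV}\geq\exp(-2k\tau-2s\eps).\]
Now $\ext^sY$ is this determinant times $\ext^se$. So Lemma \ref{lma:D} gives $\|\ext^sY\|\geq\exp(-2s\eps)$.

Choose $v_1,\dots,v_s$ with $\|v_j\|_{-k}=1$ and $\|Yv_1\wedge\dots\wedge Yv_s\|_k\geq\exp(-3s\eps)$. The vectors $Yv_j$ form a basis of $eV$. They and $y$ have norm at most $1$, so by Cramer's rule the coordinates of $y$ in this basis have absolute value at most $\exp(3s\eps)$. Thus $y=y^2v$ for some $v$ with $\|v\|_{-k}\leq\exp(3s\eps)$.

Since $y$ is invertible in $eS$, we get $e=yv$. Hence
\[\|e\|_0\leq\|y\|_k\|v\|_{-k}\leq\exp(3s\eps).\]
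By the choice of $\eps$, we conclude that $e=1$. So all indices are bounded, and the theorem follows.
\end{proof}

\end{document}
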